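\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}[section]

\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Bochner--Riesz means for periodic Schr\"odinger operators]{Bochner--Riesz means and sharp spectral multipliers for periodic Schr\"odinger operators}
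\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exact range of $L^p$ Bochner--Riesz summability for $H=-\Delta+V$ on $\R^2$, where $V$ is any smooth real periodic potential. It is the same as for the free Laplacian. On $\R^d$, $d\geq3$, we obtain the sharp index for $p\leq\frac43$ and $p\geq4$. Nothing is assumed about the band functions or the Fermi surfaces.

We also prove the corresponding maximal inequalities and H\"ormander multiplier theorems. All of these follow from an $L^p_xL^2_t$ estimate for the propagator.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the summability of expansions in Bloch waves, that is, the $L^p$ behavior of the Bochner--Riesz means
$$
S_E^\delta=(1-H/E)_+^\delta,\qquad E>0,\ \delta\geq0,
$$
of a periodic Schr\"odinger operator $H=-\Delta+V$ on $\R^d$, $d\geq2$. For $V=0$ and $p\neq2$, the Bochner--Riesz conjecture asserts that these operators are uniformly bounded on $L^p$ exactly when $\delta>s(p)-\frac12$, where
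$$
s(p):=\max\Big(d\Big|\frac1p-\frac12\Big|,\frac12\Big).
$$
We ask whether this index survives the addition of a periodic potential, which replaces the spheres $|\xi|^2=E$ by Fermi surfaces that can be singular or have vanishing curvature.

\subsection{Main result}
The following hypothesis is in force throughout.

\begin{assumption}
The potential $V\in C^\infty(\R^d)$ is real and periodic with respect to a lattice $\Gamma$ of full rank, and $H\geq0$.
\end{assumption}

The last condition is a normalization, achieved by adding a constant to $V$. The case $\inf\sigma(H)=0$ is included.

\begin{definition}
An exponent $p\in[1,\infty]$ is \emph{admissible} if $d=2$, or if $d\geq3$ and $|\frac1p-\frac12|\geq\frac14$.
\end{definition}

For $V=0$, the planar conjecture is the theorem of Carleson and Sj\"olin \cite{casj}. Its maximal and multiplier versions are due to Carbery \cite{car} and to Carbery, Gasper, and Trebels \cite{cgt}. See \cite{lrs} for a survey that covers higher dimensions. A proof of the conjecture for $V=0$, $d=3$ has been announced in \cite{oai}.

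For general periodic $V$, the best results that we know of are those valid for every operator with Gaussian heat kernel bounds; see Hebisch \cite{heb} and Duong, Ouhabaz, and Sikora \cite{dos}. They give $\delta>d|\frac1p-\frac12|$, which exceeds the conjectured index by as much as $\frac12$.

The usual ways to remove this loss are $L^p$ bounds for wave operators \cite{yaj}, spectral cluster estimates \cite{sog}, and restriction estimates for the spectral measure \cite{cosy}. The first requires a decaying potential and the second is suited to discrete spectrum. The third can fail here even in its weakest form. Indeed, the $L^1\to L^\infty$ norm of the spectral density dominates the density of states, and in the plane the latter is unbounded near every nondegenerate saddle value of a band function. The $L^p$ resolvent estimates of Mandel \cite{man}, for instance, are proved at energies where the Fermi surface is regular and curved. For background on Fermi surfaces we refer to \cite{kuc}.

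\begin{theorem}[Main Theorem]\label{main}
Let $p$ be admissible. If $\delta>s(p)-\frac12$, then
\be\label{br}
\sup_{E>0}\|S_E^\delta\|_{\B(L^p)}<\infty,
\ee
and, for $p<\infty$, $S^\delta_Ef\to f$ in $L^p$ as $E\to\infty$ for every $f\in L^p$. If in addition $p\geq2$, then
\be\label{maxbr}
\big\|\sup_{E>0}|S_E^\delta f|\big\|_{L^p}\les\|f\|_{L^p},
\ee
and for $2\leq p<\infty$ the convergence also holds almost everywhere.

Conversely, if $p\ne2$, then \eqref{br} implies that $\delta>s(p)-\frac12$.
\end{theorem}

\begin{remark}
This settles the problem for $d=2$. For $d=3$ the admissible exponents form the Stein--Tomas range. For $d\geq3$ and $\frac43<p<4$, $p\neq 2$, we do not determine the critical index.
\end{remark}

\subsection{H\"ormander multipliers}
Fix $\phi\in C^\infty_c((\frac14,4))$ with $\sum_{k\in\Z}\phi(4^{-k}x)=1$ for $x>0$. For a bounded Borel function $m$ on $[0,\infty)$ with $m(0)=0$, set
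$$
M_s:=\sup_{t>0}\|\phi\,m(t\,\cdot)\|_{H^s(\R)}.
$$
The general theorem of \cite{dos} requires the stronger norm $W^{s,\infty}$ in place of $H^s$. The passage to $H^s$ has been carried out only under additional conditions on the potential; see the discussion in \cite[Section 6]{ouh}.

\begin{theorem}\label{horm}
If $p\in(1,\infty)$ is admissible and $s>s(p)$, then $\|m(H)\|_{\B(L^p)}\les M_s$. If $s>\frac d2$, then $m(H)$ is of weak type $(1,1)$, with constant $\les M_s$.
\end{theorem}

The threshold $s(p)$ cannot be lowered. When $s(p)>\frac12$ this follows from the converse in Theorem \ref{main}, and for $s\leq\frac12$ the $H^s$ norm does not control the supremum.

\subsection{A square function for the propagator}
Both theorems are deduced from the next estimate, which is uniform in the frequency $\lambda$ and holds for arbitrarily long times.

\begin{theorem}\label{sq}
Let $p\geq2$ be admissible, $\psi\in C^\infty_c(\R)$, and $\epsilon>0$. For all $\lambda>0$ and $T\geq1$,
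\be\label{sqest}
\bigg\|\bigg(\int_{-T}^T\big|e^{itH/\lambda^2}\psi(H/\lambda^2)f\big|^2\,dt\bigg)^{1/2}\bigg\|_{L^p}\les T^{s(p)+\epsilon}\|f\|_{L^p}.
\ee
\end{theorem}

For $V=0$ this is a form of Stein's square function estimate, see \cite{lrs}. An estimate of this type also replaces a missing restriction theorem in \cite{mnss}, on the Heisenberg group.

The proof has two parts. In Section \ref{sres} we show that, at spectral resolution $1/T$, the resolvent is built from $T^\epsilon$ Fourier multipliers whose symbols are rational functions of degree $T^\epsilon$, however large the energy is. In Section \ref{srat} we prove a square function estimate for arbitrary rational multipliers, with a constant that is polynomial in the degree. The bound on the degree does the work usually done by curvature.

\subsection{Notations}
We write $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$, and $m(D)$ is the Fourier multiplier with symbol $m$. In addition:
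\begin{itemize}
\item $a\les b$ means $a\leq Cb$. The constant may depend on $V$, $\Gamma$, exponents, and fixed cutoffs, but never on the parameters $\lambda$, $T$, $R$, $N$.
\item $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\one$ denotes an indicator function.
\item $\B(X,Y)$ is the space of bounded operators from $X$ to $Y$, and $\B(X)=\B(X,X)$.
\item $\Lambda=\{n\mid n\cdot\Gamma\subset2\pi\Z\}$ is the dual lattice, and $V=\sum_{n\in\Lambda}V_ne^{in\cdot x}$.
\item $\Pi_K=\one_{[-K,K]^d}(D)$.
\item $\M$ is the Hardy--Littlewood maximal operator.
\item $cQ$ is the concentric dilate of a cube or interval $Q$.
\end{itemize}

\section{Preliminaries}

Let $E_0=\inf\sigma(H)\geq0$ and let $w>0$ be the smooth periodic solution of $Hw=E_0w$. Then
\be\label{gs}
w^{-1}(H-E_0)w=-w^{-2}\operatorname{div}(w^2\nabla).
\ee
Since $w$ is bounded above and below, the Gaussian bound for uniformly elliptic operators (see \cite{dav}) gives
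\be\label{gauss}
0\leq e^{-tH}(x,y)\les t^{-d/2}e^{-c|x-y|^2/t},\qquad t>0.
\ee
The dilation $f\mapsto f(\cdot/\lambda)$ conjugates $H/\lambda^2$ to
$$
A=A_\lambda:=-\Delta+\lambda^{-2}V(\cdot/\lambda),
$$
which satisfies \eqref{gauss} with the same constants. We first record a standard kernel bound, obtained from the wave propagator as in \cite{chgt}.

\begin{lemma}\label{ker}
Let $F$ be supported in a fixed bounded interval and let $M\geq0$ be an integer. Then
$$
|F(A)(x,y)|\les\|F\|_{C^{M+1}}\langle x-y\rangle^{-M}.
$$
\end{lemma}
\begin{proof}
Put $G(\tau)=F(\tau^2)e^{2\tau^2}$ and $q_x=e^{-A}(x,\cdot)$. Then
$$
F(A)(x,y)=\frac1{2\pi}\int_\R\widehat G(t)\langle\cos(t\sqrt A)q_y,q_x\rangle\,dt.
$$
The inner product is $O(1)$. If $|t|\leq|x-y|/2$, it is $O(e^{-c|x-y|^2})$, by \eqref{gauss} and finite speed of propagation. So it is always $\les\langle t\rangle^M\langle x-y\rangle^{-M}$. Finally, $\int\langle t\rangle^M|\widehat G|\les\|G\|_{H^{M+1}}\les\|F\|_{C^{M+1}}$.
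\end{proof}

Next we describe the bottom of the spectrum, using only basic Floquet theory \cite{kuc}.

\begin{lemma}\label{bottom}
Suppose that $E_0=0$. There exist $\kappa,E_*>0$, a real analytic function $E_1$ on $\{|k|<2\kappa\}$ with $E_1(k)\sim|k|^2$, and an operator $U=U\one_{|D|\leq\kappa}$ with the following properties. For every $M$, $|U(x,y)|\les\langle x-y\rangle^{-M}$. For every bounded Borel function $F$,
$$
F(H)U=UF(E_1(D)).
$$
If $\supp F\subset(-\infty,E_*]$, then also $F(H)=F(H)UU^*$.
\end{lemma}
\begin{proof}
Let $E_1(k)$ be the lowest band function. Applying \eqref{gs} to $k$-quasiperiodic functions shows that $E_1(k)\sim\dist(k,\Lambda)^2$, as in \cite{kisi}. The eigenvalue $E_1(0)$ is simple. Hence, for small $\kappa$ and $|k|<2\kappa$, $E_1(k)$ is analytic and the other eigenvalues are bounded away from $0$. We can choose the Bloch functions $e^{ik\cdot x}u(x,k)$ with $u$ smooth, periodic in $x$, and of mean square one.

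Take a real $\chi\in C_c^\infty(\{|k|<\kappa\})$ equal to $1$ near $0$, and let
$$
Uf(x)=(2\pi)^{-d}\int e^{ik\cdot x}u(x,k)\chi(k)\widehat f(k)\,dk.
$$
The intertwining identity is immediate, and integration by parts in $k$ gives the kernel bound. On the fiber over $k$, $UU^*$ is $\chi(k)^2$ times the projection onto the lowest eigenfunction. If $E_*$ is small, every fiber eigenvalue $\leq E_*$ is of the form $E_1(k)$ with $\chi(k)=1$. This gives the last assertion.
\end{proof}

\section{Rational approximation of the resolvent}\label{sres}

We start by finding a shell of lattice points that contains no resonance. This is a variant of the Granville--Spencer separation lemma used by Bourgain \cite{bou}; see \cite{bema} for general lattices.

\begin{lemma}\label{gap}
Let $\nu=(d+2)^{d+1}$ and let $B$ be sufficiently large, depending only on $\Lambda$. For all $\xi\in\R^d$ and $E\in\R$ there is $\rho\in[B,B^\nu]$ such that
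$$
\big||\xi+n|^2-E\big|>B\quad\text{for all }n\in\Lambda\text{ with }\rho<|n|\leq2\rho.
$$
\end{lemma}
\begin{proof}
Let $S=\{n\in\Lambda\mid||\xi+n|^2-E|\leq B\}$. If $S$ has no point with $|n|\leq2B$, take $\rho=B$. Otherwise fix such a point $n_0$ and let $\zeta=\xi+n_0$. Then
\be\label{res}
\big||v|^2+2\zeta\cdot v\big|\leq2B\quad\text{for }v\in S-n_0.
\ee
Put $r_i=B^{(d+2)^i}$ and let $W_i$ be the span of $\{v\in S-n_0\mid|v|\leq r_i\}$. For some $0\leq i\leq d$ we have $W_i=W_{i+1}$.

Choose a basis $v_1,\dots,v_q$ of $W_i$ from its spanning set. The product $v_1\wedge\dots\wedge v_q$ is a nonzero element of the lattice $\bigwedge^q\Lambda$, so its norm is $\gtrsim1$. The dual basis of $W_i$ therefore consists of vectors of length $\les r_i^{d-1}$. By \eqref{res}, $|\zeta\cdot v_a|\les r_i^2$, so the projection of $\zeta$ onto $W_i$ has length $\les r_i^{d+1}$.

If $v\in S-n_0$ and $|v|\leq r_{i+1}$, then $v\in W_i$, and \eqref{res} now gives $|v|\les r_i^{d+1}$. Thus each $n\in S$ satisfies either $|n|\les r_i^{d+1}$ or $|n|>r_i^{d+2}-2B$. We can take $\rho=r_i^{d+2}/3$.
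\end{proof}

For $\xi\in\R^d$, define self-adjoint operators on $\ell^2(\Lambda)$ by
$$
(\mathcal Vu)_n=\sum_{n'}V_{n-n'}u_{n'},\qquad (H(\xi)u)_n=|\xi+n|^2u_n+(\mathcal Vu)_n.
$$
Let $H_r(\xi)$ be the compression of $H(\xi)$ to $\{|n|\leq r\}$ and let $e_0$ be the basis vector at $n=0$. Put
$$
g^r(\xi,z)=(H_r(\xi)-z)^{-1}e_0,
$$
extended by zero to $\Lambda$. The point of the next result is that its constant does not depend on $\re z$.

\begin{proposition}\label{trunc}
For every $M$, all sufficiently large $r$, and all $z$ with $\im z>0$,
$$
\Big\|(H-z)^{-1}-\sum_{|n|\leq r}e^{in\cdot x}g_n^r(D,z)\Big\|_{\B(L^2)}\les r^{-M}(\im z)^{-2}.
$$
\end{proposition}
\begin{proof}
Fix $\xi$. Write $b=\im z$, $u=g^r(\xi,z)$, and $g=(H(\xi)-z)^{-1}e_0$, so that $\|u\|_{\ell^2}\leq1/b$. Apply Lemma \ref{gap} with $E=\re z$ and $B=(r/2)^{1/\nu}$; then $2\rho\leq r$. For a large fixed integer $L$, consider the shells
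$$
\Sigma_l=\Big\{n\in\Lambda\ \Big|\ \big||n|-\tfrac32\rho\big|<\frac{l\rho}{2L}\Big\},\qquad1\leq l\leq L.
$$
On $\Sigma_L$ we have $(|\xi+n|^2-z)u_n=-(\mathcal Vu)_n$ and $||\xi+n|^2-z|>B$. Since the $V_n$ decay rapidly and $\rho\geq B$,
$$
B\|u\|_{\ell^2(\Sigma_l)}\les\|u\|_{\ell^2(\Sigma_{l+1})}+B^{-L}\|u\|_{\ell^2},\qquad l<L.
$$
Iteration gives $\|u\|_{\ell^2(\Sigma_1)}\les B^{1-L}/b$.

Let $\pi$ be the projection onto $\{|n|\leq\frac32\rho\}$. Then
$$
(H(\xi)-z)\pi u=e_0+[\mathcal V,\pi]u.
$$
The $(n,n')$ entry of the commutator vanishes unless $n'\in\Sigma_1$ or $|n-n'|\geq\rho/(2L)$. Hence $\|[\mathcal V,\pi]u\|_{\ell^2}\les B^{1-L}/b$. Restricting the last identity to $|n|\leq r$ gives the same approximate equation with $H_r(\xi)$ in place of $H(\xi)$. So both $g$ and $u$ lie within $O(B^{1-L}b^{-2})$ of $\pi u$. As $L$ is arbitrary, for every $M$,
$$
\sup_\xi\|g(\xi,z)-g^r(\xi,z)\|_{\ell^2}\les r^{-M}b^{-2}.
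$$
For $|n|>2r$ we use this with $|n|/2$ in place of $r$, which gives $\sup_\xi|g_n|\les|n|^{-M}b^{-2}$. Consequently, again for every $M$,
$$
\sum_{n\in\Lambda}\sup_\xi|g_n-g_n^r|\les r^{-M}b^{-2}.
$$

It remains to observe that $(H-z)^{-1}f=\sum_ne^{in\cdot x}g_n(D,z)f$. When $\widehat f$ has compact support, the series converges in $H^2$, and applying $H-z$ to it returns $f$ by the definition of $g$. The general case follows by density.
\end{proof}

We now combine this with Lemma \ref{bottom} to cover all frequencies.

\begin{proposition}\label{model}
Fix $\psi\in C_c^\infty(\R)$, $0<\eta<1$, $M>0$, and $2\leq p\leq\infty$. For all $\lambda>0$ and all sufficiently large $T$ there exist a number $1\leq K\leq T^\eta$, a matrix polynomial $h(\xi)$, and operators $X_a$, $Y$ such that
\be\label{modeleq}
\Big\|\psi(A)(A-z)^{-1}-\sum_aX_a\big[(h-z)^{-1}\big]_{a0}(D)\,\Pi_KY\Big\|_{\B(L^2,L^p)}\les T^{-M}
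\ee
whenever $\im z=1/T$. Moreover:
\begin{enumerate}
\item $h(\xi)$ is Hermitian for real $\xi$, and its size and degree are $\les T^{d\eta}$;
\item the $X_a$ are uniformly bounded on $L^p(\ell^2)$;
\item if $\R^d$ is tiled by a grid of cubes $Q$ of side at least $1$, and $f$ is supported in one of them, then $\sum_Q\|\one_QYf\|_{L^p}\les\|f\|_{L^p}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{ker}, smooth compactly supported functions of $A$ are uniformly bounded on $L^p(\ell^2)$ and from $L^2$ to $L^p$. Let $\lambda_0\leq1$ be small, depending on $V$ and $\psi$.

Suppose first that $\lambda\leq\lambda_0$. If $E_0>0$, then $\psi(A)=0$. If $E_0=0$, let $U_\lambda$ be the conjugate of $U$ by the dilation, and let $e_\lambda(\xi)=\lambda^{-2}E_1(\lambda\xi)$. Since $e_\lambda(\xi)\sim|\xi|^2$, the function $\psi(e_\lambda)$ is supported in a fixed cube $[-K,K]^d$. Lemma \ref{bottom} gives
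$$
\psi(A)(A-z)^{-1}=\psi(A)U_\lambda(e_\lambda(D)-z)^{-1}\Pi_KU_\lambda^*.
$$
Let $h$ be the Taylor polynomial of $e_\lambda$ at $0$ of degree $\lfloor T^\eta\rfloor$, viewed as a $1\times1$ matrix. For small $\lambda_0$ we have $|e_\lambda-h|\les2^{-T^\eta}$ on the cube. Thus \eqref{modeleq} holds with $X_0=\psi(A)U_\lambda$ and $Y=U_\lambda^*$. The kernel of $U_\lambda$ is $\les\lambda^{-d}\langle(x-y)/\lambda\rangle^{-2d}$, so (2) and (3) follow from Schur's test.

Now let $\lambda\geq\lambda_0$ and take $K=r=T^\eta$. Every derivative of the potential of $A$ is bounded uniformly in $\lambda$. By elliptic regularity, $\Delta^L\overline\psi(A)$ is uniformly bounded on $L^2$ for each $L$, and so $\|\psi(A)(1-\Pi_K)\|_{\B(L^2)}\les K^{-2L}$. If $\psi_1\in C_c^\infty$ equals $1$ on $\supp\psi$, then
$$
\psi(A)(A-z)^{-1}(1-\Pi_K)=\psi_1(A)(A-z)^{-1}\psi(A)(1-\Pi_K)
$$
has norm $\les TK^{-2L}$ from $L^2$ to $L^p$. To the remaining term $\psi(A)(A-z)^{-1}\Pi_K$ we apply the rescaled Proposition \ref{trunc}, with an error $\les r^{-L}T^2\lambda^{-2}$. For large $L$ this proves \eqref{modeleq}, with
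$$
h(\xi)=\lambda^{-2}H_r(\lambda\xi),\qquad X_n=\psi(A)e^{in\cdot x/\lambda}\quad(|n|\leq r),\qquad Y=I.
$$
Properties (1)--(3) are clear in this case.
\end{proof}

\section{Rational Fourier multipliers}\label{srat}

A function on $\R^d$ is called \emph{rational of degree $\leq N$} if it is a quotient of complex polynomials of degree at most $N$, the denominator having no real zeros. The goal of this section is the following estimate.

\begin{theorem}\label{rat}
Let $R\geq2$, $N\geq1$, and $4\leq p\leq\infty$. Let $m_j$, $1\leq j\leq R$, be rational of degree $\leq N$ on $\R^d$, with $\sum_j|m_j|^2\leq1$. If $f$ is supported in a cube of side $R$, then for every $\epsilon>0$
$$
\Big\|\Big(\sum_j|m_j(D)\Pi_1f|^2\Big)^{1/2}\Big\|_{L^p}\les N^7R^{s(p)-\frac12+\epsilon}\|f\|_{L^p}.
$$
\end{theorem}

We use the $L^4$ method of Fefferman \cite{fef2} and C\'ordoba \cite{cor2}. Multipliers attached to one curve with degenerate curvature, or to its dilates, were treated in \cite{sjo,sezi,cla}. Here the curves are unrelated to one another.

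Until the last proof of this section, $d=2$. Consider arrays $m=(m_{\alpha j})$ of bounded functions supported in $[-4,4]^2$, where $1\leq j\leq R$ and $\alpha$ runs through an arbitrary finite set. Let $\|m\|_*$ be the best constant in
$$
\Big\|\Big(\sum_{\alpha,j}|m_{\alpha j}(D)f_\alpha|^2\Big)^{1/2}\Big\|_{L^4}\leq\|m\|_*\Big\|\Big(\sum_\alpha|f_\alpha|^2\Big)^{1/2}\Big\|_{L^4},
$$
for $f_\alpha$ supported in a common square of side $R$. All bounds will be independent of the number of indices $\alpha$.

We use two elementary facts. First, the Hausdorff--Young and H\"older inequalities give $\|m_{\alpha j}(D)f_\alpha\|_{L^4}\les R\|m_{\alpha j}\|_{L^2}\|f_\alpha\|_{L^2}$, and hence
\be\label{negl}
\|m\|_*\les R^2\sup_{\alpha,j}\|m_{\alpha j}\|_{L^2}.
\ee
We may therefore discard any array whose entries are $O(R^{-2})$ in $L^2$. Second, by the vector-valued M.~Riesz theorem, for arbitrary intervals $I_i$,
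\be\label{riesz}
\Big\|\Big(\sum_i|\one_{I_i}(D_1)F_i|^2\Big)^{1/2}\Big\|_{L^4}\les\Big\|\Big(\sum_i|F_i|^2\Big)^{1/2}\Big\|_{L^4}.
\ee

The first lemma is a directional inequality of Rubio de Francia type. Results with sharp logarithmic constants are proved in \cite{adhpr}. With a loss of $R^\epsilon$ there is a short argument.

\begin{lemma}\label{par}
Fix $C_0\geq1$ and let $\omega$ belong to a bounded subset of $C_c^\infty(\R^2)$. For each $\alpha$ let $\{k_\theta\}_{\theta\in\Theta_\alpha}$ be a family of at most $R^{C_0}$ kernels of the form
$$
\widehat k_\theta(\xi)=\omega(L_\theta^{-1}(\xi-\xi_\theta)),\qquad L_\theta\in GL_2(\R),\ \|L_\theta^{\pm1}\|\leq R^{C_0}.
$$
Assume that $\sum_{\theta\in\Theta_\alpha}|\widehat k_\theta|^2\les\mu$ for each $\alpha$, where $\mu\geq1$. Then
$$
\Big\|\Big(\sum_\alpha\sum_{\theta\in\Theta_\alpha}|k_\theta*f_\alpha|^2\Big)^{1/2}\Big\|_{L^4}\les\mu^{1/2}R^\epsilon\Big\|\Big(\sum_\alpha|f_\alpha|^2\Big)^{1/2}\Big\|_{L^4}.
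$$
\end{lemma}
\begin{proof}
Let $\K$ be the maximal operator over rectangles of all sizes and directions with eccentricity at most $R^{2C_0}$. C\'ordoba's theorem \cite{cor1} states that $\|\K\|_{\B(L^2)}\les(\log R)^C$. By duality, it is enough to show that for each $\alpha$, each $v\geq0$, and each $\epsilon>0$,
\be\label{wt}
\sum_{\theta\in\Theta_\alpha}\int|k_\theta*f|^2v\les\mu R^{3\epsilon}\int|f|^2\K v.
\ee

Put $|x|_\theta=|L_\theta^Tx|$, $w_\theta=|\det L_\theta|(1+|x|_\theta)^{-3}$, and $v_\theta=w_\theta*v$. Then
$$
v_\theta\les\K v,\qquad w_\theta*v_\theta\les v_\theta,\qquad v_\theta(x)\leq(1+|x-y|_\theta)^3v_\theta(y).
$$
We can write $k_\theta=k'_\theta*k_\theta$ with $|k_\theta'|\les w_\theta$. So, by the Cauchy--Schwarz inequality, $v$ may be replaced by $v_\theta$ on the left of \eqref{wt}.

Split $k_\theta=k_\theta^0+k_\theta^1$, where $k_\theta^0=k_\theta\one_{|x|_\theta\leq R^\epsilon}$. Since $|k^1_\theta|\les R^{-C_0}w_\theta$, the total contribution of the $k_\theta^1$ is $\les\int|f|^2\K v$, and $\sum_\theta|\widehat{k^0_\theta}|^2\les\mu$.

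Let $G_t=\{\K v>cR^{-3\epsilon}t\}$, with $c$ small. If $v_\theta(x)>t$, then $G_t$ contains every $y$ with $|x-y|_\theta\leq R^\epsilon$, so $k_\theta^0*f(x)=k^0_\theta*(f\one_{G_t})(x)$. By Plancherel's theorem,
$$
\sum_\theta\int|k_\theta^0*f|^2v_\theta=\int_0^\infty\sum_\theta\int_{v_\theta>t}|k^0_\theta*f|^2\,dx\,dt\les\mu\int_0^\infty\int_{G_t}|f|^2\,dx\,dt.
$$
This proves \eqref{wt}.
\end{proof}

By an \emph{arc} we mean a smooth function $\gamma:J\to[-1,1]$, either convex or concave, on an open interval $J\subset(-1,1)$. The interval may be empty.

\begin{lemma}\label{strip}
Let $R^{-4}\leq h\leq1$ and $\mu\geq1$, and let $\gamma_{\alpha j}:J_{\alpha j}\to[-1,1]$ be arcs. Assume that, for each $\alpha$, every vertical segment of length $h$ meets the graph of $\gamma_{\alpha j}$ for at most $\mu$ indices $j$. Let $\beta$ belong to a bounded subset of $C_c^\infty([-3,3])$, and put
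$$
b_{\alpha j}(\xi)=\one_{J_{\alpha j}}(\xi_1)\,\beta\Big(\frac{\xi_2-\gamma_{\alpha j}(\xi_1)}h\Big).
$$
Then $\|b\|_*\les\mu^{1/2}R^\epsilon$.
\end{lemma}
\begin{proof}
After splitting the array in two and reflecting, we may assume that all the arcs are convex.

\emph{Step 1: decomposition.} For an arc $\gamma$, partition $J$ into the maximal dyadic intervals $I$ such that $3I\subset J$ and $|I|\osc_{3I}\gamma'\leq h$. The triple of the parent of $I$ lies in $7I$. By maximality,
\be\label{turn}
7I\subset J\quad\Longrightarrow\quad\osc_{7I}\gamma'>\frac h{2|I|}.
\ee
The intervals with $\dist(I,\partial J)<R^{-4}$ lie within $2R^{-4}$ of $\partial J$, and we discard them by \eqref{negl}. Convexity gives $|\gamma'(t)|\leq2/\dist(t,\partial J)$. So $|\gamma'|\leq2R^4$ on the remaining intervals, and \eqref{turn} shows that they have length $\gtrsim R^{-8}$.

At the cost of a factor $O(\log R)$, we keep only intervals of a single length $\ell$, the same for all arcs, whose positions lie in a single residue class modulo $7$. For a given arc the intervals $7I$ are then disjoint, and all but $O(1)$ of them lie in $J$. For the retained intervals put
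$$
F_{\alpha jI}=\one_I(D_1)b_{\alpha j}(D)f_\alpha,\qquad F_{\alpha j}=\sum_IF_{\alpha jI}.
$$

\emph{Step 2: orthogonality.} Fix two arcs $\gamma=\gamma_{\alpha j}$ and $\tilde\gamma=\gamma_{\tilde\alpha\tilde j}$, with domains $J$ and $\tilde J$. We claim that each $\zeta\in\R^2$ lies in the Fourier support of $F_{\alpha jI}F_{\tilde\alpha\tilde j\tilde I}$ for only $O(1)$ pairs $(I,\tilde I)$.

The function
$$
g(t)=\gamma(t)+\tilde\gamma(\zeta_1-t)-\zeta_2
$$
is convex on $J\cap(\zeta_1-\tilde J)$. Each pair in question gives a point $t$ in the closure of $I$, with $\zeta_1-t$ in the closure of $\tilde I$ and $|g(t)|\leq6h$. In particular, $I$ determines $\tilde I$.

Suppose that intervals $I_1<\dots<I_q$ with $7I_i\subset J$ occur, where $q\geq5$, and let $t_i$ be the corresponding points. These are at least $6\ell$ apart. So there are $\tau_-\in(t_1,t_2)$ and $\tau_+\in(t_{q-1},t_q)$ with $|g'(\tau_\pm)|\leq2h/\ell$. The interval $[\tau_-,\tau_+]$ contains $7I_3,\dots,7I_{q-2}$. By the convexity of $\tilde\gamma$ and \eqref{turn},
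$$
\frac{4h}\ell\geq g'(\tau_+)-g'(\tau_-)\geq\gamma'(\tau_+)-\gamma'(\tau_-)\geq(q-4)\frac h{2\ell}.
$$
Hence $q\leq12$, which proves the claim. By Plancherel's theorem,
\be\label{rev}
\Big\|\Big(\sum_{\alpha,j}|F_{\alpha j}|^2\Big)^{1/2}\Big\|_{L^4}^4=\sum_{\alpha,j,\tilde\alpha,\tilde j}\|F_{\alpha j}F_{\tilde\alpha\tilde j}\|_{L^2}^2\les\Big\|\Big(\sum_{\alpha,j,I}|F_{\alpha jI}|^2\Big)^{1/2}\Big\|_{L^4}^4.
\ee

\emph{Step 3: linearization.} Let $c_I$ be the center of $I$ and let $a_I$ be the affine function tangent to $\gamma$ at $c_I$. Set $u=(\xi_2-a_I(\xi_1))/h$ and $\sigma=(\gamma-a_I)/h$. Then $\sigma$ is convex, $|\sigma|\leq\frac12$ on $I$, and $|\sigma|\leq\frac32$ on $3I$. For $\xi_1\in I$,
$$
b_{\alpha j}(\xi)=\beta(u-\sigma(\xi_1))=\beta(u+1)-\int_{-1}^1\beta'(u-\tau)\one_{\sigma(\xi_1)>\tau}\,d\tau.
$$
The set $\{\xi_1\in I\mid\sigma>\tau\}$ consists of at most two intervals.

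Fix $\chi\in C_c^\infty((-\frac32,\frac32))$ equal to $1$ on $[-\frac12,\frac12]$. By \eqref{riesz} and Minkowski's inequality, it suffices to bound the right side of \eqref{rev} with $F_{\alpha jI}$ replaced by $k_{\alpha jI}*f_\alpha$, where
$$
\widehat k_{\alpha jI}(\xi)=\chi\Big(\frac{\xi_1-c_I}\ell\Big)\tilde\beta(u)
$$
and $\tilde\beta$ is $\beta(\cdot+1)$ or $\beta'(\cdot-\tau)$. This symbol is supported where $\xi_1\in3I\subset J_{\alpha j}$ and $|\xi_2-\gamma_{\alpha j}(\xi_1)|\leq6h$. Therefore $\sum_{j,I}|\widehat k_{\alpha jI}|^2\les\mu$. By Step 1, the number of pairs $(j,I)$ and the quantities $\ell^{-1}$, $h^{-1}$, $|\gamma'(c_I)|$ are bounded by a fixed power of $R$. Lemma \ref{par} completes the proof.
\end{proof}

The degree enters only through the next lemma.

\begin{lemma}\label{cell}
Let $P$ be a real polynomial of degree $\les N$. Up to a null set, $\{P>0\}\cap(-1,1)^2$ is the disjoint union of $O(N^3)$ subsets of the form
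$$
\{\xi\mid\xi_1\in J,\ \gamma_-(\xi_1)<\xi_2<\gamma_+(\xi_1)\},
$$
which we call cells. Here $\gamma_\pm$ are arcs on $J$ and, for each constant $c$, the function $\gamma_+-\gamma_--c$ either vanishes identically or has $O(N^2)$ zeros.
\end{lemma}
\begin{proof}
Assume $P\neq0$. Let $Z$ be the product of the distinct real irreducible factors of $(\xi_2^2-1)P$ that involve $\xi_2$. Remove from $(-1,1)$ the zeros of the other factors, and the zeros of the leading coefficient and of the discriminant of $Z$ in $\xi_2$. These are $O(N^2)$ points. Over each remaining interval the roots of $Z$ are simple. The real ones are $O(N)$ analytic functions with disjoint graphs, including the constants $\pm1$, and $P$ has constant sign between consecutive graphs.

Each real root $\gamma$ belongs to one irreducible factor $Y$. With subscripts denoting derivatives, along its graph
$$
\gamma''=-Y^\sharp/Y_2^3,\qquad Y^\sharp=Y_{11}Y_2^2-2Y_{12}Y_1Y_2+Y_{22}Y_1^2.
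$$
If $Y$ divides $Y^\sharp$, then $\gamma$ is affine. Otherwise, by B\'ezout's theorem, $Y$ and $Y^\sharp$ have at most $3(\deg Y)^2$ common zeros, and we remove their first coordinates too. This leaves $O(N^2)$ intervals, over which every real root is convex or concave, and so $O(N^3)$ cells.

Finally, let $\gamma_\pm$ belong to the factors $Y^\pm$. If $Y^-(\xi)$ and $Y^+(\xi_1,\xi_2+c)$ are coprime, B\'ezout's theorem bounds the number of zeros of $\gamma_+-\gamma_--c$. If not, they are proportional. Then $\gamma_+-c$ is a root of $Z$, so it agrees with $\gamma_-$ everywhere or nowhere on $J$.
\end{proof}

\begin{proposition}\label{plane}
Let $m_{\alpha j}$ be rational of degree $\leq N$ on $\R^2$, with $\sum_j|m_{\alpha j}|^2\leq1$ for each $\alpha$. Then $\|\one_{(-1,1)^2}\,m\|_*\les N^7R^\epsilon$.
\end{proposition}
\begin{proof}
By taking real and imaginary parts, we may assume that the $m_{\alpha j}$ are real, of degree $\leq2N$, with positive denominators. Write
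$$
m_{\alpha j}=\int_0^1(\one_{m_{\alpha j}>t}-\one_{m_{\alpha j}<-t})\,dt.
$$
We discard the range $t<R^{-2}$ by \eqref{negl}. As $\int_{R^{-2}}^1dt/t\les\log R$, it suffices to prove that the sets $\Omega_{\alpha j}=\{m_{\alpha j}>t\}\cap(-1,1)^2$ satisfy
\be\label{sets}
\|\one_\Omega\|_*\les N^7R^\epsilon t^{-1}.
\ee
For fixed $\alpha$, each point lies in at most $\mu=t^{-2}$ of these sets.

By Lemma \ref{cell} and the triangle inequality, at the cost of a factor $O(N^3)$ we may replace each $\Omega_{\alpha j}$ by one of its cells. We discard the part of the cell where $\gamma_+-\gamma_-\les R^{-4}$, and split the rest according to the dyadic size of $\gamma_+-\gamma_-$. At a further cost of $O(N^2\log R)$, we may shrink each $J$ so that
$$
h<\gamma_+-\gamma_-\leq2h\quad\text{on }J,
$$
with one value $h\in[R^{-4},1]$ for all cells.

Cells whose lower boundaries meet a given vertical segment of length $h$ have a common point. The same is true for upper boundaries. So both families of arcs satisfy the hypothesis of Lemma \ref{strip}, at width $h$ and at every smaller width.

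Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta=1$ on $[1,\infty)$. Put $u_\pm=(\xi_2-\gamma_\pm(\xi_1))/h$. Almost everywhere on $J\times\R$, the indicator of the cell equals
$$
[\one_{u_->0}-\vartheta(u_-)]-[\one_{u_+>0}-\vartheta(u_+)]+[\vartheta(u_-)-\vartheta(u_+)].
$$
For the first two brackets, let $\beta(u)=\vartheta(2u)-\vartheta(u)$, let $L\geq0$ be minimal with $2^{-L}h\leq R^{-4}$, and write
$$
\one_{u>0}-\vartheta(u)=\sum_{0\leq l<L}\beta(2^lu)+[\one_{u>0}-\vartheta(2^Lu)].
$$
Lemma \ref{strip} applies to each of the $O(\log R)$ terms of the sum, and \eqref{negl} applies to the remainder. For the third bracket,
$$
\vartheta(u_-)-\vartheta(u_+)=\int_0^2\vartheta'(u_--\tau)\,\one_{\gamma_+-\gamma_->\tau h}\,d\tau.
$$
The last indicator is that of a union of $O(N^2)$ intervals in $\xi_1$. By \eqref{riesz} and Lemma \ref{strip}, this bracket contributes $\les N^2\mu^{1/2}R^\epsilon$. Collecting the factors gives \eqref{sets}.
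\end{proof}

The free index $\alpha$ allows us to add variables by means of mixed norms, a device that goes back to \cite{heri}.

\begin{proof}[Proof of Theorem \ref{rat}]
Write $x=(x',x'')\in\R^2\times\R^{d-2}$, and let $F=(m_j(D)\Pi_1f)_j$, an $\ell^2$-valued function. We claim that
\be\label{mixed}
\|F\|_{L^4_{x'}L^2_{x''}}\les N^7R^\epsilon\|f\|_{L^4_{x'}L^2_{x''}}.
\ee
For $d=2$ this is Proposition \ref{plane}. For $d\geq3$ we may assume that $f$ is smooth. Let $\tilde f(x',\xi'')$ be its Fourier transform in $x''$. Then
$$
\|F(x',\cdot)\|_{L^2}^2=c\int_{[-1,1]^{d-2}}\sum_j\big|\big(\one_{(-1,1)^2}m_j(\cdot,\xi'')\big)(D')\tilde f(x',\xi'')\big|^2\,d\xi'',
$$
and the integrand is continuous in $\xi''$. Apply Proposition \ref{plane} to the Riemann sums of this integral, with $\alpha$ indexing the sample points. Fatou's lemma then gives \eqref{mixed}.

Since $\widehat F$ is supported in $[-1,1]^d$ and $p\geq4$, Young's inequality gives $\|F\|_{L^p}\les\|F\|_{L^4_{x'}L^2_{x''}}$. By H\"older's inequality,
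$$
\|f\|_{L^4_{x'}L^2_{x''}}\leq R^{2(\frac14-\frac1p)+(d-2)(\frac12-\frac1p)}\|f\|_{L^p}=R^{s(p)-\frac12}\|f\|_{L^p}.
$$
Together with \eqref{mixed}, these two bounds prove the theorem.
\end{proof}

\section{The propagator}

\begin{proof}[Proof of Theorem \ref{sq}]
By dilation we may replace $H/\lambda^2$ by $A$. The case $p=2$ is trivial, so by interpolation it suffices to treat $p\geq4$. We may take $T$ large. By complex conjugation it is enough to estimate
$$
\mathcal Gf=\bigg(\int_0^T|e^{-itA}\psi(A)f|^2\,dt\bigg)^{1/2}.
$$
Let $\eta>0$ be small and put $R=T^{1+\eta}$.

Suppose first that $f$ is supported in a cube of side $R$. For $\im z>0$ we have $\int_0^\infty e^{itz}e^{-itA}\,dt=-i(A-z)^{-1}$. Plancherel's theorem in $t$ therefore gives the pointwise bound
\be\label{planch}
(\mathcal Gf)^2\les\int_\R\big|\psi(A)(A-E-i/T)^{-1}f\big|^2\,dE.
\ee
Choose $C_1\geq1$ with $\supp\psi\subset[-C_1/2,C_1/2]$. For $|E|\geq C_1$, the operator in \eqref{planch} has norm $\les|E|^{-1}$ on $L^p$, by Lemma \ref{ker}. By Minkowski's inequality, this range contributes $\les\|f\|_{L^p}$ to $\|\mathcal Gf\|_{L^p}$.

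In the range $|E|\leq C_1$, write $E+i/T=z_j:=(j+\tau+i)/T$, with $0\leq\tau<1$ and integers $|j|\les T$. The contribution of this range is at most a constant times
\be\label{disc}
T^{1/2}\sup_\tau\Big\|\Big(\sum_j\big|T^{-1}\psi(A)(A-z_j)^{-1}f\big|^2\Big)^{1/2}\Big\|_{L^p}.
\ee
We insert \eqref{modeleq}. For large $M$ the errors are harmless, because $\|f\|_{L^2}\leq R^{d/2}\|f\|_{L^p}$.

Fix a row index $a$, and let $m_j=T^{-1}[(h-z_j)^{-1}]_{a0}$. By Cramer's rule, $m_j$ is rational of degree $\les T^{2d\eta}$. Since $h(\xi)$ is Hermitian, the spectral theorem gives
$$
\sum_j|m_j(\xi)|^2\leq\sum_j\|T^{-1}(h(\xi)-z_j)^{-1}e_0\|^2\leq\sup_{y\in\R}\sum_{j\in\Z}\frac1{1+(y-j)^2}\les1.
$$
Cut $Yf$ into pieces supported in cubes of side $R$. After a dilation by $K$, Theorem \ref{rat} applies to each piece, with $KR\leq T^{1+2\eta}$ in place of $R$. The number of indices $j$ is less than $KR$ because $T$ is large. We sum over the pieces and over the $O(T^{d\eta})$ values of $a$, using properties (2) and (3) of Proposition \ref{model}. This bounds \eqref{disc}, and yields
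\be\label{loc}
\|\mathcal Gf\|_{L^p}\les T^{s(p)+C\eta}\|f\|_{L^p},
\ee
where $C$ depends only on $d$.

For general $f$, tile $\R^d$ by cubes $Q$ of side $R/3$. By Lemma \ref{ker}, for $0\leq t\leq T$ the kernel of $e^{-itA}\psi(A)$ is $\les T^{M+1}\langle x-y\rangle^{-M}$. Hence, for $x\in Q$,
$$
\mathcal Gf(x)\les\mathcal G(\one_{3Q}f)(x)+T^{M+\frac32}\int_{|x-y|\geq R/3}\frac{|f(y)|}{|x-y|^M}\,dy.
$$
If $M$ is large in terms of $\eta$, the last term has $L^p$ norm $\les\|f\|_{L^p}$. We apply \eqref{loc} to the first term and take the $\ell^p$ norm over $Q$. This proves \eqref{sqest} once $C\eta\leq\epsilon$.
\end{proof}

\section{Bochner--Riesz means and H\"ormander multipliers}

Fix real functions $\psi,\tilde\psi\in C_c^\infty((0,\infty))$ with $\psi=1$ on $[\frac14,4]$ and $\tilde\psi=1$ on $\supp\psi$. Put $H_k=4^{-k}H$ and $P_k=\tilde\psi(H_k)$. For $2\leq p\leq\infty$,
\be\label{lp}
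\big\|(P_kf)_k\big\|_{\ell^p_kL^p}\les\|f\|_{L^p},\qquad\Big\|\sum_kP_kf_k\Big\|_{L^{p'}}\les\big\|(f_k)_k\big\|_{\ell^{p'}_kL^{p'}}.
\ee
The first bound holds for $p=2$ by the spectral theorem, for $p=\infty$ by Lemma \ref{ker}, and in between by interpolation. The second is its dual.

\begin{proof}[Proof of Theorem \ref{main}]
Let $p\geq2$ and choose $s(p)<s<\delta+\frac12$. Write $E=4^k\theta$ with $1\leq\theta<4$. Take $\chi\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ on $[-\frac14,\frac14]$. For $x\geq0$, split
$$
(1-x/\theta)_+^\delta=\chi(x)(1-x/\theta)^\delta+F_\theta(x).
$$
By Lemma \ref{ker}, the first part contributes $\les\M f$ to $|S^\delta_Ef|$. The functions $F_\theta$ are supported in $[\frac14,4]$ and are bounded in $H^s$. By Fourier inversion and the Cauchy--Schwarz inequality,
$$
\sup_\theta|F_\theta(H_k)f|\les\bigg(\int_\R\langle t\rangle^{-2s}\big|e^{itH_k}\psi(H_k)P_kf\big|^2\,dt\bigg)^{1/2}.
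$$
Theorem \ref{sq}, applied on dyadic time intervals, bounds the $L^p$ norm of the right side by a constant times $\|P_kf\|_{L^p}$. We dominate the supremum over $k$ by the $\ell^p$ norm and use \eqref{lp}. This proves \eqref{maxbr}. By duality, \eqref{br} follows for all admissible $p$.

It suffices to check convergence for $f\in C_c^\infty$. Expand
$$
1-\chi(x)=\sum_{l\geq0}\big(\chi(2^{-l-1}x)-\chi(2^{-l}x)\big)
$$
and factor $2^{-l}x$ out of the $l$-th term. Lemma \ref{ker} gives $\|(1-\chi(H/E))f\|_{L^p}\les E^{-1}\|Hf\|_{L^p}$. The same bound holds for $(S^\delta_E-1)\chi(H/E)f$, whose multiplier is smooth and vanishes at $0$. With \eqref{br}, this gives convergence in $L^p$. The convergence is also uniform, because $(1+H)^{-d}\in\B(L^2,L^\infty)$, $(1+H)^df\in L^2$, and $S_E^\delta\to I$ strongly on $L^2$. Almost everywhere convergence for $f\in L^p$ then follows from \eqref{maxbr}.

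The converse is proved by transplantation, as in \cite{kst}. If \eqref{br} holds, the operators $(1-A_\lambda)_+^\delta$ are uniformly bounded on $L^p$. As $\lambda\to\infty$, $A_\lambda\to-\Delta$ in the norm resolvent sense. Since $1$ is not an eigenvalue of $-\Delta$, it follows that $(1-A_\lambda)^\delta_+\to(1+\Delta)_+^\delta$ strongly on $L^2$. Hence $(1+\Delta)^\delta_+$ is bounded on $L^p$. For $p\neq2$, this forces $\delta>0$ by Fefferman's theorem \cite{fef1} and $\delta>d|\frac1p-\frac12|-\frac12$ by Herz's necessary condition \cite{her}.
\end{proof}

To sum over scales in Theorem \ref{horm}, we use a Calder\'on--Zygmund decomposition in which the heat semigroup supplies the cancellation, following \cite{heb,dumc}. A related criterion is proved in \cite{syy}.

\begin{proof}[Proof of Theorem \ref{horm}]
Normalize $M_s=1$. We show that $m(H)$ is of weak type $(p,p)$ whenever $1\leq p<2$ is admissible and $s>s(p)$. These conditions persist when $p>1$ is slightly decreased, so the strong bounds follow by Marcinkiewicz interpolation and duality.

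Let $m_k=\phi\,m(4^k\cdot)$, so that $m(H)=\sum_km_k(H_k)$. Decompose $m_k=\sum_{l\geq0}m_{kl}$, where
$$
m_{kl}(x)=\frac{\psi(x)}{2\pi}\int_{2^l\leq1+|t|<2^{l+1}}\widehat{m_k}(t)e^{itx}\,dt.
$$
By the Cauchy--Schwarz inequality, Theorem \ref{sq} for $p'$, and duality, there is $\epsilon>0$ such that
\be\label{piece}
\|m_{kl}(H_k)\|_{\B(L^p)}\les2^{-\epsilon l}.
\ee
Since $\|\widehat{m_k}\|_{L^1}\les1$, we also have $\|m_{kl}\|_{C^{d+2}}\les2^{(d+2)l}$.

Let $f\in L^p\cap L^2$ and $\alpha>0$. Let $Q$ run through the maximal dyadic cubes on which the mean of $|f|^p$ exceeds $\alpha^p$. Denote the side of $Q$ by $2^{-j(Q)}$, and put $f_Q=\one_Qf$. Then
$$
\|f_Q\|_{L^1}\les\alpha|Q|,\qquad\sum_Q|Q|\leq\alpha^{-p}\|f\|_{L^p}^p,\qquad|f|\leq\alpha\ \text{ a.e.\ outside }\bigcup Q.
$$
The bounds below are uniform over finite subsums in $k$ and $Q$, which justifies the manipulations by a limit in $L^2$. Write $f=g+\sum_Qb_Q$, where
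$$
b_Q=(1-e^{-H_{j(Q)}})f_Q,\qquad g=\one_{(\bigcup Q)^c}f+\sum_Qe^{-H_{j(Q)}}f_Q.
$$

By \eqref{gauss}, $|\langle e^{-H_{j(Q)}}f_Q,u\rangle|\les\alpha\int_Q\M u$ for all $u\in L^2$. Hence $\|g\|_{L^2}^2\les\alpha^{2-p}\|f\|_{L^p}^p$. As $m(H)$ is bounded on $L^2$,
$$
|\{|m(H)g|>\alpha\}|\les\alpha^{-p}\|f\|_{L^p}^p.
$$

We split the remaining sum $\sum_{k,l,Q}m_{kl}(H_k)b_Q$ as $\Sigma_1+\Sigma_2$, where $\Sigma_1$ consists of the terms with $|k-j(Q)|>(d+3)l$.

The function $m_{kl}(x)(1-e^{-4^{k-j}x})$ has $C^{d+2}$ norm $\les2^{(d+2)l}\min(1,4^{k-j})$. Lemma \ref{ker} with $M=d+1$ therefore gives
$$
\|m_{kl}(H_k)b_Q\|_{L^1((2Q)^c)}\les2^{(d+2)l-|k-j(Q)|}\,\alpha|Q|.
$$
Thus the $L^1$ norm of $\Sigma_1$ outside $\bigcup2Q$ is $\les\alpha\sum|Q|$, and $|\{|\Sigma_1|>\alpha\}|\les\sum|Q|$.

For $\Sigma_2$, put $b_j=\sum_{j(Q)=j}b_Q$. By \eqref{gauss} and the disjointness of the cubes, $\sum_j\|b_j\|_{L^p}^p\les\|f\|_{L^p}^p$. Since $m_{kl}(H_k)=P_km_{kl}(H_k)$, the bounds \eqref{lp} and \eqref{piece} give
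$$
\|\Sigma_2\|_{L^p}\leq\sum_{l\geq0}\sum_{|i|\leq(d+3)l}\Big\|\sum_km_{kl}(H_k)b_{k+i}\Big\|_{L^p}\les\sum_{l\geq0}(1+l)2^{-\epsilon l}\|f\|_{L^p}\les\|f\|_{L^p}.
$$
Chebyshev's inequality completes the weak type estimate, and with it the proof.
\end{proof}

\end{document}
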